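\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}

\title[Seshadri constants of complete intersections]{Seshadri constants of very general complete intersections in all dimensions and codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

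\begin{abstract}
Combining degenerations of plane cubics with towers of cyclic covers, we compute the Seshadri constants of very general complete intersections. There is an absolute constant $C$ such that, in dimension $n$ and degree $D\ge C^n$, the Seshadri constant at $r$ very general points equals $\sqrt[n]{D/r}$ for every $r\ge 1$. No condition is imposed on the number of equations or on their individual degrees. Intersections of quadrics show that a threshold exponential in $n$ is necessary.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\bbP^{n+c}$ be a smooth complete intersection of dimension $n$, type $(d_1,\ldots,d_c)$ and degree $D=d_1\cdots d_c$. Blow up $r$ very general points of $X$, and denote by $\calE$ the sum of the exceptional divisors and by $H$ the pull-back of the hyperplane class. The Seshadri constant $\eps(X;r)$ is the largest number $t$ such that $H-t\calE$ is nef. A nef class has non-negative top self-intersection, so
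\begin{equation}\label{volume}
\eps(X;r)\le \sqrt[n]{D/r}.
\end{equation}
For the plane, equality for $r\ge 10$ is the asymptotic form of Nagata's conjecture \cite{Nagata}, recently proved in \cite{OAI1}. By \cite{OAI2,OAI3}, equality holds on every smooth polarized variety once $r$ is large enough, and an explicit bound for $r$ is given in \cite{Ito2}.

These theorems leave open the case of few points, and in particular the problem of finding the Seshadri constant of a very general complete intersection at one point. For very general hypersurfaces the lower bound $\lfloor\sqrt[n]{D}\rfloor$ is due to Steffens \cite{Steffens} in dimension two and to Ito \cite{Ito1} in general. Rollenske \cite{Rollenske} proved that $\eps(X;1)=\sqrt D$ for very general surfaces in $\bbP^3$ of degree $D\ge 4$, $D\ne 5,7$, and Cao \cite{Cao} studies Nagata's inequalities on complete intersection surfaces. In dimension at least three we know of no earlier case in which \eqref{volume} was shown to be an equality for $r=1$ and $D$ not an $n$-th power.

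Here we solve the problem, in each dimension, for all but finitely many types. We prove in Theorem \ref{main} that there is an absolute constant $C$ such that a very general complete intersection of dimension $n$ and degree $D\ge C^n$ satisfies
$$\eps(X;r)=\sqrt[n]{D/r}\qquad\text{for all } r\ge 1.$$
The hypothesis involves only the degree, so it applies to intersections of many quadrics as well as to hypersurfaces. Our constant $C$ is very large, and we do not decide what happens in all the remaining types. Some of them are true exceptions, and they show that $C^n$ cannot be replaced by a function of subexponential growth.

The proof treats all monomial valuations at once. To each type we attach a set of simplices which bound the orders of vanishing of forms. Two operations produce new simplices from old ones. The first lengthens one edge and shortens another by an arbitrary real factor $\lambda\ge 3$. It extends the degeneration of theta functions from \cite{OAI1}, as presented by Tevelev \cite{Tevelev}. The second adds an equation of degree $e$ and multiplies one edge by $e$. It is the cyclic cover used for surfaces in \cite{Rollenske}. The difficulty is that the branch divisor must osculate a transcendental germ produced by the first operation, while its degree may be as low as $2$.

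The ground field is $\bbC$, and $n\ge 2$. \emph{Very general} means outside a countable union of proper closed subsets.

Section 2 reduces the theorem to a statement on monomial valuations. Sections 3 and 4 construct the two operations. Section 5 deals with equations of large degree. Section 6 deals with equations of small degree and completes the proof. In Section 7 we draw consequences for cones of divisors and for symplectic packings.

\section{Monomial valuations}

A \emph{type} is an unordered list $\bfd=(d_1,\ldots,d_c)$ of integers $d_i\ge 2$, and its \emph{degree} is $D=d_1\cdots d_c$. An \emph{integral complete intersection} of type $\bfd$ is an $n$-dimensional variety $X\subset\bbP^{n+c}$ whose homogeneous ideal is prime and generated by forms of degrees $d_1,\ldots,d_c$. It may be singular. The empty type corresponds to $\bbP^n$. We denote by $R=\bigoplus R_l$ the homogeneous coordinate ring of $X$. All local constructions take place in the affine part $x_0=1$, where we regard forms as functions. The functions coming from $R_1$ are called \emph{linear}.

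A \emph{chart} on $X$ is a system $z=(z_1,\ldots,z_n)$ of holomorphic coordinates centered at a smooth point. A vector $\bfa\in\bbR_{>0}^n$ defines a valuation on germs at this point,
$$v_{z,\bfa}\Big(\sum c_uz^u\Big)=\min\Big\{\frac{u_1}{a_1}+\cdots+\frac{u_n}{a_n}\ :\ c_u\ne 0\Big\}.$$
For a real number $l\ge 0$, let $P_l(\bfa)$ be the span of the monomials $z^u$ with $\sum u_i/a_i\le l$.

\begin{lemma}\label{change}
Let $z,z'$ be two charts with the same center. If $v_{z,\bfa}(z_i')\ge 1/a_i$ for all $i$, then $v_{z,\bfa}=v_{z',\bfa}$.
\end{lemma}

\begin{proof}
The hypothesis gives $v_{z,\bfa}\ge v_{z',\bfa}$. Hence, for every $l$, the ideal $\{v_{z',\bfa}>l\}$ is contained in the ideal $\{v_{z,\bfa}>l\}$. Both have colength $\dim P_l(\bfa)$, so they are equal.
\end{proof}

\begin{definition}
A chart $z$ on $X$ is \emph{$(\bfa,k)$-bounded} if $v_{z,\bfa}(F)\le l$ for all $l\le k$ and all non-zero $F\in R_l$. The vector $\bfa$ is \emph{admissible} for the type $\bfd$ if $a_1\cdots a_n=D$ and, for every $k$, some integral complete intersection of type $\bfd$ has an $(\bfa,k)$-bounded chart. The type is \emph{full} if every $\bfa$ with $a_1\cdots a_n=D$ is admissible.
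\end{definition}

Both the variety and the chart are allowed to depend on $k$. The standard affine coordinates on $\bbP^n$ show that $(1,\ldots,1)$ is admissible for the empty type.

We shall often pass to limits in the following way. Fix finitely many points of a complex manifold, with a chart and a weight vector at each of them. Let $V_t$, $t>0$, be finite-dimensional spaces of holomorphic functions defined near these points. We say that $V_t$ \emph{converges} to $V_0$ if there are bases of the $V_t$ which converge to a basis of $V_0$ as $t\to 0$, uniformly near the points. The assertion that no non-zero element has value greater than $l$ at all the given points says that a certain finite matrix of Taylor coefficients defines an injective map. So, if it holds for $V_0$, it holds for $V_t$ when $t$ is small.

\begin{lemma}\label{scaling}
Let $z$ be an $(\bfa,k)$-bounded chart, and put
$$\rho_t(z)=(t^{1/a_1}z_1,\ldots,t^{1/a_n}z_n).$$
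For $l\le k$, the spaces $\{F\circ\rho_t: F\in R_l\}$ converge, uniformly on compact subsets of $\bbC^n$, to a subspace of $P_l(\bfa)$.
\end{lemma}

\begin{proof}
Choose a basis $F_1,\ldots,F_s$ of $R_l$ compatible with the filtration defined by $v=v_{z,\bfa}$. The initial forms of the $F_i$ are linearly independent and belong to $P_l(\bfa)$. They are the limits of the functions $t^{-v(F_i)}F_i\circ\rho_t$.
\end{proof}

To pass from bounds on multiplicities to nefness, we use a theorem of de Fernex, K\"uronya and Lazarsfeld \cite[Theorem A]{dFKL}. Let $L$ be a divisor and $A$ a very ample divisor on a smooth projective variety of dimension $n$. The theorem says that, if $L$ is not ample, then for every sufficiently small rational $s>0$ there is $i>0$ such that $h^i(k(L-sA))$ is not $o(k^n)$, where $k$ runs over the integers clearing the denominator of $s$.

\begin{proposition}\label{reduction}
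Put $\eps=\sqrt[n]{D/r}$. If $\bfa=(r\eps,\eps,\ldots,\eps)$ is admissible for $\bfd$, then $\eps(X;r)=\eps$ for a very general complete intersection $X$ of type $\bfd$. Moreover, no non-zero section of $\calO_X(k)$ has multiplicity greater than $k\eps$ at each of $r$ very general points.
\end{proposition}

\begin{proof}
Fix $k$. Write a non-zero $f\in P_k(\bfa)$ as $\sum_u f_u(z_1)z_2^{u_2}\cdots z_n^{u_n}$, and choose $u$ with $f_u\ne 0$. Then $\deg f_u\le r(k\eps-|u|)$, so $f_u$ has order at most $k\eps-|u|$ at one of the points $1,\ldots,r$. Thus $f$ has multiplicity at most $k\eps$ at one of the points $(i,0,\ldots,0)$, $1\le i\le r$. By Lemma \ref{scaling}, some integral complete intersection of type $\bfd$ has $r$ distinct smooth points such that no non-zero element of $R_k$ has multiplicity greater than $k\eps$ at all of them.

Let $U$ be the space of regular sequences of forms of degrees $d_1,\ldots,d_c$, and let $T\to U$ parametrize $r$-tuples of distinct smooth points on the corresponding schemes. This morphism is smooth, $U$ is open in an affine space, and the general fiber is irreducible. Hence $T$ is irreducible. The spaces $R_k$ have constant dimension and form a vector bundle on $U$. The property just obtained is the injectivity of a map from this bundle to a bundle of jets, so it holds on a non-empty open subset $T_k\subset T$. A very general $X$ with very general points lies in all the $T_k$. Since $H^0(X,\calO_X(k))=R_k$, this proves the second assertion.

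Let $Y$ be the blow-up of $X$ at these points and let $\calI$ be their ideal sheaf. Put $L_t=H-t\calE$, where $t\in(0,\eps)$ is rational. If $kt$ is an integer, then $H^i(Y,kL_t)=H^i(X,\calI^{kt}(k))$. A section of $kL_t$ is determined by its Taylor coefficients of orders between $kt$ and $k\eps$ at the $r$ points. Therefore
$$h^0(kL_t)\le (D-rt^n)\frac{k^n}{n!}+O(k^{n-1}).$$
For large $k$, the sequence $0\to\calI^{kt}(k)\to\calO_X(k)\to\calO_X/\calI^{kt}\to 0$ gives $h^i(kL_t)=0$ for $i\ge 2$, and
$$0\le h^1(kL_t)=h^0(kL_t)-\dim R_k+r\binom{kt+n-1}{n}\le O(k^{n-1}).$$
Choose a rational $\delta\in(0,t)$ such that $L_\delta$ is ample. For small rational $s>0$ the class $L_t-sL_\delta$ is a positive multiple of $L_{t'}$ with $t<t'<\eps$, so its higher cohomology satisfies the same estimates. By the theorem quoted above, $L_t$ is ample. Letting $t\to\eps$ and using \eqref{volume}, we get $\eps(X;r)=\eps$.
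\end{proof}

\begin{remark}
Admissibility is a version of the minimality of valuations studied for the plane in \cite{DHKRS}. The first paragraph of the proof is the usual collision of fat points along a curve, due in the plane to Evain; see \cite[\S 2]{Tevelev}.
\end{remark}

\section{The Tate cubic}

For $0<q<1$, let $E_q=\bbC^*/q^{\bbZ}$, with coordinate $\xi$ on $\bbC^*$. Denote by $L_q(m)$ the space of rational functions on $E_q$ with a pole of order at most $m$ at the origin and no other poles. For $m\ge 1$ the series
$$\theta_{m,s}(\xi)=\sum_{\nu\in\bbZ}(-1)^{m\nu}q^{s\nu+m\nu(\nu-1)/2}\,\xi^{s+m\nu}$$
satisfy $\theta_{m,s}(q\xi)=(-\xi)^{-m}\theta_{m,s}(\xi)$. The zeros of $\theta_{1,1}$ are simple and form the set $q^{\bbZ}$. Hence the quotients $\theta_{m,s}/\theta_{1,1}^m$, where $s$ runs over any $m$ consecutive integers, are a basis of $L_q(m)$.

\begin{lemma}\label{theta}
Fix a real number $\beta\in(0,1)$ and put $\xi=q^{-\beta}\eta$. As $q\to 0$, the space $L_q(m)$ converges near $\eta=1$ to a space of Laurent polynomials in $\eta$ with exponents in $[(\beta-1)m,\beta m]$.
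\end{lemma}

\begin{proof}
The case $m=0$ is clear. For $m\ge 1$ take the $m$ integers $s$ such that $\sigma=s-\beta m$ lies in $[0,m)$. We have
$$q^{\beta s}\theta_{m,s}=\sum_{\nu}(-1)^{m\nu}q^{\sigma\nu+m\nu(\nu-1)/2}\,\eta^{s+m\nu}.$$
The exponent of $q$ is zero for $\nu=0$, and also for $\nu=1$ if $\sigma=0$. In all other cases it is positive. So the limit is $\eta^s$ if $\sigma>0$, and $\eta^s+(-1)^m\eta^{s+m}$ if $\sigma=0$. These limits are linearly independent and have exponents in $[\beta m,\beta m+m]$. Since $q^{\beta}\theta_{1,1}\to\eta$, it remains to divide by $\eta^m$.
\end{proof}

The real parameter $\beta$ is what allows $\lambda$ to vary continuously in the next lemma.

\begin{lemma}\label{plane}
Let $0<a\le b$ and $\lambda\ge 3$ be real numbers, and put $h=a/\lambda$, $w=\lambda b$. Fix finitely many real numbers $\kappa\ge 0$. There is a holomorphic germ $\phi$ at $1$, with $\phi(1)=0$, such that the chart $z=(x-\phi(y),\,y-1)$ on $\bbC^2$ has the following property. For each of the given $\kappa$, every non-zero $f(x,y)\in P_\kappa(a,b)$ satisfies $v_{z,(h,w)}(f)\le\kappa$.
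\end{lemma}

\begin{proof}
Put
$$J=\min\{a/2,\,b/3\},\qquad M=ab/J=\max\{2b,\,3a\}.$$
Then $J<M\le w$. So we can choose an integer $p$ and a number $\beta\in(0,1)$ with
$$w=pJ+(1-\beta)M.$$
Note that $pJ\ge\beta M$. We shall degenerate $P_\kappa(a,b)$ twice.

Let $\Gamma=x^2-4y^3+g_2y+g_3$ be a Weierstrass equation of $E_q$. Give $x$ and $y$ the degrees $1/a$ and $1/b$. Then $\Gamma$ has degree $1/J$. If $f\in P_\kappa(a,b)$ and $f=\Gamma^jg$, with $g$ not divisible by $\Gamma$, then $g$ has degree at most $\kappa-j/J$. On $E_q$ the functions $x$ and $y$ have poles of orders $3\le M/a$ and $2\le M/b$. Hence
$$0\ne g|_{E_q}\in L_q(m_j),\qquad m_j=\lfloor M(\kappa-j/J)\rfloor.$$
Near the point $\eta=1$ of the affine cubic, extend $\eta$ to a holomorphic function on the plane, and use $u=\Gamma$ and $\eta$ as coordinates. As $t\to 0$, the function $t^{-j}f(tu,\eta)$ converges to $u^jg|_{E_q}(\eta)$. Take a basis of $P_\kappa(a,b)$ compatible with the filtration by powers of $\Gamma$. We see that the spaces $\{f(tu,\eta)\}$ converge, near $(u,\eta)=(1,1)$, to a subspace of
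$$W_q=\bigoplus_{0\le j\le\kappa J}u^jL_q(m_j).$$

By Lemma \ref{theta}, as $q\to 0$ the space $W_q$ converges to a space $W_0$ of Laurent polynomials in $u,\eta$. Substitute $u=\zeta\eta^p$. The monomials $\zeta^j\eta^s$ which occur in $W_0$ have $(j,s)\in\kappa\Delta$, where $\Delta$ is the triangle with vertices
$$(0,(\beta-1)M),\qquad (0,\beta M),\qquad (J,pJ).$$
The projection of $\Delta$ to the $s$-axis is $[(\beta-1)M,pJ]$, of length $w$. Its area is $JM/2=hw/2$, so its longest section by a line $s=\mathrm{const}$ has length $h$. Consequently, for $0\le i\le\kappa h$, the values of $s$ for which the section of $\kappa\Delta$ is non-empty and has length at least $i$ form an interval of length $w(\kappa-i/h)$.

Let $f=\sum_s f_s(\zeta)\eta^s$ be a non-zero element of $W_0$, and let $(\zeta-1)^i$ be the highest power of $\zeta-1$ dividing it. The extreme exponents of each non-zero $f_s$ differ by at least $i$. So $i\le\kappa h$, and all $s$ with $f_s\ne 0$ lie in the interval just described. The coefficient of $(\zeta-1)^i$ in $f$ is then a non-zero Laurent polynomial in $\eta$, whose order at $\eta=1$ is at most $w(\kappa-i/h)$. In the chart $(\zeta-1,\eta-1)$, with the vector $(h,w)$, the value of $f$ is therefore at most $i/h+(\kappa-i/h)=\kappa$.

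This bound passes from $W_0$ to $W_q$ for small $q$. We fix such a $q$ and then take $t$ small, for all the given $\kappa$ at once. The result is a chart $(z_1,z_2)$ at some point $(x_0,y_0)$ of the plane in which the required bounds hold.

It remains to normalize the chart. The bounds persist when we add to $z_1$ a small multiple of $x-x_0$, so we may assume that $\partial z_1/\partial x\ne 0$ at the center. The spaces $P_\kappa(a,b)$ are invariant under translations, so we may assume that the center is $(0,1)$. Then $z_1$ is a unit times $x-\phi(y)$ for some germ $\phi$. Since $h\le w$, every function vanishing at the center has value at least $1/w$. By Lemma \ref{change}, the chart $(x-\phi(y),y-1)$ defines the same valuation.
\end{proof}

\begin{remark}
For $a=b$ this is essentially the valuative form of Nagata's conjecture proved in \cite[Theorem C]{Tevelev}. The idea of obtaining a triangle with a free parameter as a limit of theta functions comes from \cite{OAI1}, and the count along rows goes back to Dumnicki \cite{Dumnicki}. What we need in addition is that the ratio $b/a$ is an arbitrary real number and that the condition on $\lambda$ does not depend on it.
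\end{remark}

\begin{proposition}\label{transfer}
Let $z$ be an $(\bfa,k)$-bounded chart on $X$. Let $i\ne j$, $a_i\le a_j$ and $\lambda\ge 3$. Define $\bfa'$ by replacing $(a_i,a_j)$ with $(a_i/\lambda,\lambda a_j)$. Then $X$ has an $(\bfa',k)$-bounded chart of the form
$$z_i'=z_i-\phi(z_j),\qquad z_j'=z_j-\tau,\qquad z_\nu'=z_\nu\quad(\nu\ne i,j),$$
where $\tau\ne 0$ and $\phi$ is a holomorphic germ vanishing at $\tau$. In particular, if $\bfa$ is admissible for a type, then so is $\bfa'$.
\end{proposition}

\begin{proof}
Expand a non-zero $f\in P_l(\bfa)$, $l\le k$, in the variables other than $z_i,z_j$. The coefficient of a monomial of value $\mu$ belongs to $P_{l-\mu}(a_i,a_j)$. Apply Lemma \ref{plane} to the finitely many numbers $\kappa=l-\mu$ which can occur, and complete the resulting chart by the other variables. In this chart on $\bbC^n$, with the vector $\bfa'$, the value of $f$ is at most $\mu+(l-\mu)=l$.

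By Lemma \ref{scaling}, for small $t$ the same holds for $F\circ\rho_t$, for all non-zero $F\in R_l$. Transport the chart by $\rho_t$ and multiply each coordinate by a suitable constant. It takes the stated form, with $\tau=t^{1/a_j}$.
\end{proof}

We call the passage from $\bfa$ to $\bfa'$ a \emph{transfer}. We call $\bfa$ \emph{balanced} if $\max a_i<9\min a_i$. The entries of a balanced vector with product $A^n$ lie in the interval $(A/9,9A)$.

\begin{corollary}\label{balanced}
A type of degree $D$ is full if all balanced vectors with product $D$ are admissible.
\end{corollary}

\begin{proof}
If $a_j\ge 9a_i$, then $\bfa$ is obtained by a transfer from the vector in which both entries are replaced by $\sqrt{a_ia_j}$. This replacement decreases $\sum_\nu(\log a_\nu)^2$ by at least $2(\log 3)^2$. After finitely many replacements we reach a balanced vector.
\end{proof}

\section{Cyclic covers}

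A transfer moves two entries further apart. To return to a vector with equal entries we add equations. For surfaces, the relation between cyclic covers and monomial valuations is due to Rollenske \cite[\S 3]{Rollenske}.

\begin{proposition}\label{cover}
Let $z$ be an $(\bfa,ek)$-bounded chart on an integral complete intersection $X\subset\bbP^{n+c}$ of type $\bfd$, where $e\ge 2$. Suppose that $z_i$ is given by a form $G\in R_e$. Then the equations of $X$, together with
$$y^e=G,$$
define an integral complete intersection $X'\subset\bbP^{n+c+1}$ of type $(\bfd,e)$. Replacing $z_i$ by the linear function $y$, and $a_i$ by $ea_i$, we obtain an $(\bfa',k)$-bounded chart on $X'$.
\end{proposition}

\begin{proof}
The form $G$ has order one along a prime divisor through the center of the chart. By Eisenstein's criterion, $y^e-G$ is irreducible over the fraction field of $R$. The ring $R'=R[y]/(y^e-G)$ is free over $R$, so it is a domain.

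Over the center of the chart, $X'$ is given by $y^e=z_i$. So it is smooth there, with the stated coordinates. The new valuation $v'$ extends $v=v_{z,\bfa}$ and is invariant under $y\mapsto\omega y$, where $\omega^e=1$. For a non-zero $F\in R'_l$ with $l\le k$, the norm $\prod_\omega F(x,\omega y)$ is a non-zero element of $R_{el}$. Its value is $ev'(F)$, hence $ev'(F)\le el$.
\end{proof}

We refer to this construction as the \emph{cover of degree $e$ along $z_i$}. If $z_i$ is linear, it is available for every $e$, because we can multiply a linear form by $x_0^{e-1}$. It is also available when the new entry is a largest one.

\begin{corollary}\label{largest}
Suppose that $\bfa$ is admissible for $\bfd$ and that $ea_i\ge a_j$ for all $j$. Then the vector obtained by multiplying $a_i$ by $e$ is admissible for $(\bfd,e)$.
\end{corollary}

\begin{proof}
Take an $(\bfa,ek)$-bounded chart $z$. Choose $n$ linear functions which are coordinates centered at the same point, and let $G$ be the Taylor polynomial of $z_i$ of degree $e$ in these functions. The difference $z_i-G$ vanishes to order at least $e+1$, so its value is at least $(e+1)/\max a_j>1/a_i$. By Lemma \ref{change} we may replace $z_i$ with $G$, and Proposition \ref{cover} applies.
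\end{proof}

\begin{corollary}\label{inherit}
A type which contains a full type as a sublist is full.
\end{corollary}

\begin{proof}
Let $\bfd$ be full of degree $D$, and take a vector with product $eD$. Dividing a largest entry by $e$ gives a vector admissible for $\bfd$. By Corollary \ref{largest}, the type $(\bfd,e)$ is full. Now use induction.
\end{proof}

\section{Equations of large degree}

When all equations have large degree, we can make all the transfers first, on $\bbP^n$, and then take the covers.

\begin{lemma}\label{projective}
Suppose that $a_1\cdots a_n=1$ and that no $a_i$ lies in the interval $(3^{-4},3^4)$. Then $\bfa$ is admissible for the empty type.
\end{lemma}

\begin{proof}
Write the entries less than $1$ as $3^{-\alpha_1},3^{-\alpha_2},\ldots$, and the others as $3^{\gamma_1},3^{\gamma_2},\ldots$. All $\alpha_i$ and $\gamma_j$ are at least $4$, and $\sum\alpha_i=\sum\gamma_j=S$. It suffices to find a matrix $(t_{ij})$ with row sums $\alpha_i$, column sums $\gamma_j$ and entries in $\{0\}\cup[1,\infty)$. Indeed, starting from $(1,\ldots,1)$, we then make a transfer with $\lambda=3^{t_{ij}}$ for each non-zero $t_{ij}$. At every step the entry that decreases is at most $1$ and the entry that increases is at least $1$, so Proposition \ref{transfer} applies.

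Divide $[0,S]$ into consecutive intervals $I_i$ of lengths $\alpha_i$, and also into consecutive intervals $J_j$ of lengths $\gamma_j$. Let $t_{ij}$ be the length of $I_i\cap J_j$. This matrix has the correct row and column sums. Call a cell of the common subdivision \emph{short} if its length lies in $(0,1)$.

A short cell is not a whole interval of either subdivision. So it is the final part of an interval of one subdivision and the initial part of an interval of the other. Suppose it is the final part of $I_i$ and the initial part of $J_{j+1}$; the other case is symmetric. Its two neighbors $I_i\cap J_j$ and $I_{i+1}\cap J_{j+1}$ have length at least $3$. Subtract $1$ from $t_{ij}$ and $t_{i+1,j+1}$, and add $1$ to $t_{i,j+1}$ and $t_{i+1,j}$. This preserves the row and column sums. Do this for all short cells. A cell has at most two short neighbors, so all non-zero entries of the resulting matrix are at least $1$.
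\end{proof}

\begin{proposition}\label{large}
Let $\bfd$ be a type of degree $A^n$. If $A\ge 3^6$ and $d_i\ge 3^6A$ for all $i$, then $\bfd$ is full.
\end{proposition}

\begin{proof}
Since $d_i>A$ for all $i$, we have $c<n$. Let $\bfa$ be a balanced vector with product $A^n$, ordered so that $a_1\ge\cdots\ge a_n$. Then $a_i/d_i<3^{-4}$ for $i\le c$, and $a_j>3^4$ for all $j$. By Lemma \ref{projective}, the vector
$$(a_1/d_1,\ldots,a_c/d_c,\,a_{c+1},\ldots,a_n)$$
is admissible for the empty type. Multiply its $i$-th entry by $d_i$, in the order $i=c,c-1,\ldots,1$. Each time the new entry is a largest one, so Corollary \ref{largest} shows that $\bfa$ is admissible for $\bfd$. We conclude by Corollary \ref{balanced}.
\end{proof}

\section{Equations of small degree}

The previous argument fails for quadrics. After a transfer the two entries differ by a factor of at least $9$, and Corollary \ref{largest} does not let us double the smaller one. We get around this by keeping the coordinate of the smaller entry linear throughout the construction. A tower of covers along $z_j$ makes many powers of $z_j$ linear. A transfer moves the center to a point with $z_j\ne 0$, and there these powers approximate any function of $z_j$ to high order.

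We fix the constants
$$K=3^{18},\qquad m=3^6K^3=3^{60},\qquad N=3^{64}.$$
They satisfy
\begin{equation}\label{constants}
2^N\ge 3^{N/2}\ge 3^{18m+21}=27K^{m+1}.
\end{equation}

\begin{proposition}\label{small}
A type which consists of at least $Nn$ integers, none greater than $K$, is full.
\end{proposition}

\begin{proof}
Let $A^n$ be the degree, so that $A\ge 2^N$. Put $B=A/(27K)$. By \eqref{constants}, $B\ge K^m$. Fix $k$ and a balanced vector $\bfa$ with product $A^n$. By Corollary \ref{balanced} it is enough to construct an $(\bfa,k)$-bounded chart.

We start from the standard chart on $\bbP^n$ with the vector $(1,\ldots,1)$. We use the integers $d_1,d_2,\ldots$ in order, each as the degree of one cover. At every moment the product of the entries of the current vector $\mathbf b$ equals the product of the integers already used, and the current chart is $(\mathbf b,kD')$-bounded, where $D'$ is the product of the unused integers. Propositions \ref{transfer} and \ref{cover} preserve these two properties.

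First we build the towers. For $j=2,\ldots,n$ in turn, take covers along the $j$-th coordinate, and stop when the next cover would make the $j$-th entry exceed $a_j/3$. These covers are available because the coordinate is linear at the start and after each cover. We do not run out of integers, since the product of those used is less than $a_2\cdots a_n<A^n$. The vector is now $(1,D_2,\ldots,D_n)$, where
\begin{equation}\label{towers}
B<\frac{a_j}{3K}<D_j\le\frac{a_j}{3}.
\end{equation}
As $D_j>K^m$, the $j$-th tower consists of more than $m$ covers. The successive $j$-th coordinates are linear, and each is a proper power of the next. So, if $z$ denotes the current chart, there are $m$ distinct positive integers $e_1,\ldots,e_m$, depending on $j$, such that
\begin{equation}\label{powers}
z_j^{e_1},\ldots,z_j^{e_m}\quad\text{are linear functions.}
\end{equation}

Next we change $D_j$ into $a_j$, for $j=2,\ldots,n$ in turn. At the beginning of the $j$-th step the following will hold: the vector is
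$$(b,a_2,\ldots,a_{j-1},D_j,\ldots,D_n)$$
with $b\le B$, the coordinate $z_1$ is linear, and the functions $z_j,\ldots,z_n$ still satisfy \eqref{powers}. This is true for $j=2$, with $b=1$.

Take covers along the first coordinate, and stop when the next cover would make $b$ exceed $B$. Again we do not run out of integers. If all of them were used, the entries would have product $A^n$, and \eqref{towers} would give $b\ge a_1>A/9>B$. Thus we reach
$$B/K<b\le B<D_j.$$
By \eqref{towers}, the number $\lambda=a_j/D_j$ lies in $[3,3K)$. Apply Proposition \ref{transfer} to the first and $j$-th entries. They become $b'=b/\lambda$ and $a_j$, and the corresponding coordinates become $z_1-\phi(z_j)$ and $z_j-\tau$, with $\tau\ne 0$. We have
\begin{equation}\label{ratio}
\frac{a_j}{b'}<\frac{9A\cdot 3K^2}{B}=3^6K^3=m.
\end{equation}

The operator $(z_j\,d/dz_j)^i$ sends $z_j^{e}$ to $e^iz_j^{e}$. Since $\tau\ne 0$, the Vandermonde determinant shows that the functions \eqref{powers} form a basis of $\bbC\{z_j-\tau\}/(z_j-\tau)^m$. So there is a linear combination $\psi(z_j)$ of them with
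$$\psi\equiv\phi \pmod{(z_j-\tau)^m}.$$
By \eqref{ratio}, the new valuation takes on $\psi-\phi$ a value at least $m/a_j>1/b'$. Lemma \ref{change} lets us replace the first coordinate by $z_1-\psi(z_j)$, which is linear. Also $b'\le B$, and the functions $z_{j+1},\ldots,z_n$ have not changed. This completes the $j$-th step.

After the last step the vector is $(b,a_2,\ldots,a_n)$, and the first coordinate is linear. Use all the remaining integers for covers along the first coordinate. The product of the entries becomes $A^n$, so the first entry becomes $a_1$. The resulting chart is $(\bfa,k)$-bounded.
\end{proof}

We now put the two cases together.

\begin{theorem}\label{main}
Let $C=3^6K^N$. Every type of degree $D\ge C^n$ is full. Consequently, a very general complete intersection $X$ of dimension $n$ and of such a type satisfies
$$\eps(X;r)=\sqrt[n]{D/r}\qquad\text{for all } r\ge 1.$$
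\end{theorem}

\begin{proof}
By Corollary \ref{inherit}, it is enough to find a full sublist. If at least $Nn$ of the $d_i$ are at most $K$, Proposition \ref{small} gives one. Otherwise the $d_i$ greater than $K$ have product at least $D/K^{Nn}\ge 3^{6n}$.

If one of them is at least $3^{6n}$, write it as $A^n$. Then $A\ge 3^6$ and $A^n\ge A^2\ge 3^6A$, so this integer alone is a full type by Proposition \ref{large}.

If all of them are less than $3^{6n}$, choose a minimal sublist of them with product $A^n\ge 3^{6n}$. By minimality $A^n<3^{12n}$. Hence $3^6A<3^{18}=K$, and Proposition \ref{large} applies again.

The last assertion follows from Proposition \ref{reduction}, since there are only countably many values of $r$.
\end{proof}

\begin{remark}
Let $X$ be a smooth intersection of $n-1$ quadrics in $\bbP^{2n-1}$. The lines of $X$ through a given point are defined by $2n-2$ equations in $\bbP^{2n-2}$, so there is at least one. Thus $\eps(X;1)=1<\sqrt[n]{D}$, although $D=2^{n-1}$. The threshold in Theorem \ref{main} is therefore optimal up to the value of $C$, which we have not tried to make small. Other exceptions are the K3 surfaces of degrees $6$ and $8$ studied in \cite{GK}.
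\end{remark}

\section{Applications}

The theorem gives a lower bound which is multiplicative in the degrees and holds for every type.

\begin{corollary}
A very general complete intersection $X$ of dimension $n$ and of any type $(d_1,\ldots,d_c)$ satisfies
$$C^{-1}\sqrt[n]{d_1\cdots d_c}\le\eps(X;1)\le\sqrt[n]{d_1\cdots d_c}.$$
\end{corollary}

\begin{proof}
If $D<C^n$, use that $\eps(X;1)\ge 1$ because $\calO_X(1)$ is very ample. Otherwise apply Theorem \ref{main}.
\end{proof}

We can also describe the cones of divisors on the blow-up at one point.

\begin{corollary}
Let $n\ge 3$, let $X$ be as in Theorem \ref{main}, and let $Y$ be its blow-up at a very general point. The nef cone of $Y$ is spanned by $H$ and $H-\sqrt[n]{D}\,\calE$, and its pseudoeffective cone is spanned by $\calE$ and $H-\sqrt[n]{D}\,\calE$. If $D$ is not an $n$-th power, then $Y$ is not a Mori dream space.
\end{corollary}

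\begin{proof}
By the Lefschetz theorem, $H$ and $\calE$ generate the Picard group of $Y$. The two cones are given by the two assertions of Proposition \ref{reduction} for $r=1$. The nef cone of a Mori dream space is rational.
\end{proof}

For example, by Proposition \ref{small} a very general intersection of $c\ge Nn$ quadrics has $\eps(X;1)=2^{c/n}$. If $c$ is prime to $n$, this is an algebraic number of degree exactly $n$.

Our last application needs no genericity. By McDuff and Polterovich \cite{MP}, if $H-t\calE$ is ample on the blow-up of $X$ at $r$ points, then $r$ disjoint standard balls of capacity $t$ embed symplectically into $(X,\omega)$, where $\omega$ is the Fubini--Study form in the hyperplane class. Such a ball has volume $t^n/n!$, and $X$ has volume $D/n!$.

\begin{corollary}
Let $X$ be any smooth complete intersection of dimension $n$ and degree at least $C^n$. For every $r\ge 1$, symplectic packings of $(X,\omega)$ by $r$ equal balls fill a fraction of the volume arbitrarily close to $1$. In particular, the Gromov width of $X$ is $\sqrt[n]{D}$.
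\end{corollary}

\begin{proof}
The smooth complete intersections of a given type form a connected family, so they are all symplectomorphic by Moser's theorem. We may therefore assume that $X$ is very general. Then $H-t\calE$ is ample for all rational $t$ with $0<t<\sqrt[n]{D/r}$, by Theorem \ref{main} and the proof of Proposition \ref{reduction}.
\end{proof}

\end{document}
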